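\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title[Topological Freezing]{How long does Hamiltonian Monte Carlo stay in one topological sector of a lattice gauge theory?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

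\begin{abstract}
Simulations of four-dimensional lattice gauge theory stop changing their topological charge as the lattice spacing $a$ is reduced. This effect, called topological freezing, is well documented numerically, but its explanation has been heuristic. We prove that it occurs for the Wilson action with gauge group $\SU(N)$, for every $N\ge2$. At coupling $g$ on a lattice with $L^4$ sites, Hamiltonian Monte Carlo (HMC), Langevin dynamics and all single-link algorithms change the charge at rate at most $L^4\exp(-(8\pi^2-o(1))/g^2)$. For the Langevin and heat-bath dynamics we prove a matching lower bound. In the continuum limit at fixed physical volume the rate is therefore $a^{11N/3-4+o(1)}$, which is $a^{7+o(1)}$ for $\SU(3)$. Our main tool is an integer-valued charge that ignores the lattice defects known as dislocations. It shows that the action barrier between topological sectors is exactly the instanton action $8\pi^2$.
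\end{abstract}

\section{Introduction}

Hamiltonian Monte Carlo (HMC) was invented for lattice gauge theory \cite{DKPR}. Together with link-update methods such as the heat bath, it still produces most of the numerical results in that subject. These algorithms are judged by how they slow down as the lattice spacing $a$ tends to zero at fixed physical volume. Most observables appear to have autocorrelation times of order at most $a^{-2}$. The topological charge $Q$ does far worse, and on fine lattices it hardly changes at all \cite{DPV,SSV,Lu10}. This \textit{topological freezing} remains a major obstacle to lattice QCD; see \cite{Bon} for recent work. Whether the slowdown is a power of $a$ or is exponential in $1/a$ was discussed in \cite{DPV,DMV}, and the data of \cite{SSV} fit both $a^{-5}$ and $e^{c/a}$. In this paper we prove that freezing occurs, and we compute the rate at which the charge changes.

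The main example is $\SU(3)$ gauge theory with the Wilson action on a periodic lattice of side $L$. Fixing the physical volume means that $L\propto1/a$ and, by the usual scaling relation, that the coupling $g$ satisfies
\begin{equation}\label{eq:su3}
g^2\log L\to 8\pi^2/11 .
\end{equation}
Start HMC, Langevin dynamics or any single-link algorithm in equilibrium. Corollary \ref{cor:cont} says that, with probability tending to one, the charge is well defined and \textit{does not change once} in time $a^{-7+o(1)}$. For Langevin and heat-bath dynamics, the probability of a change in unit time is $a^{7+o(1)}$. So the exponent $7$ is sharp, and changes of the charge are not exponentially rare.

This exponent is the one suggested by a semiclassical argument: to change $Q$, an instanton must shrink to the size of a few lattice spacings, and small instantons are rare \cite{LTW,DMV,AT}. L\"uscher \cite{Lu10} found numerically that fields lying between the sectors have probability of order $a^6$, and related this to the freezing of HMC. Rigorous work has concerned other regimes, such as fast mixing at strong coupling \cite{SZZ} and slow mixing for the gauge group $\Z_2$ \cite{SPKL,Mal}. We know of no earlier proof of freezing, with any exponent, along the continuum limit of a four-dimensional non-abelian theory.

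Our results have three limitations. They are asymptotic, and say nothing quantitative about the couplings now simulated. We do not construct the continuum limit, and in particular we do not prove that $Q$ has a non-degenerate limit law; the bounds on changes of $Q$ do not need this, but their translation into a bound on the spectral gap does. Finally, a lower bound on the frequency of changes is not an upper bound on the autocorrelation time, since a change might be undone.

\subsection{Barrier Results}

In the continuum, a field of non-zero charge has action at least $8\pi^2$. On the lattice there are no sectors to begin with, because the space of fields is connected. L\"uscher \cite{Lu82} and Phillips and Stone \cite{PS} showed that sectors appear if every plaquette is close to the identity. However, one plaquette can violate this condition at a tiny cost in action. Even with the full geometric definition of the charge there are \textit{dislocations}, lattice-scale fields with non-zero charge and action well below $8\pi^2$ \cite{PT,Goc}. For $\SU(3)$ their numerically determined action is about $27$ in our normalization, compared with $8\pi^2\approx79$. Under \eqref{eq:su3} we have $L^4\approx e^{28.7/g^2}$, so dislocations are expected to be present somewhere in a typical field. No argument that simply excludes them can then prove freezing. Earlier remedies smooth the field numerically or change the action \cite{PT,HS,DHZ}.

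We keep the Wilson action and remove the dislocations from the definition of the charge. Theorem \ref{thm:barrier} constructs, for each $s<8\pi^2$, a locally constant integer charge on the set of all fields whose action in every ball of a fixed radius is less than $s$. It also shows that this is impossible for $s>8\pi^2$.

\subsection*{When can an algorithm avoid freezing?}

Our upper bound applies to every sampler that has continuous paths, preserves the Wilson measure, and moves each link at a speed with Gaussian tails. The sampler enters the bound only through that speed. Changing the kinetic energy of HMC or making a change of variables can therefore lower the exponent only if it moves links at a speed that grows like a power of $1/a$. The bound does not apply to open boundary conditions \cite{LS}, or to methods that pass through other measures, such as those of \cite{Bon}.

\subsection{Guide to Paper}

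Section \ref{sec:alg} defines the model and the algorithms. Section \ref{sec:barrier} constructs the charge and identifies the barrier. Section \ref{sec:appl} gives the upper and lower bounds on the rate, their form in the continuum limit, and an extension of the upper bound to dynamical quarks. Section \ref{sec:disc} lists open problems. Most proofs are in the appendices.

\subsection{Basic Notation}

We fix $N\ge2$ and write $\|\cdot\|$ for the Hilbert--Schmidt norm. For a matrix-valued $2$-form $F$ we put $|F|^2=\sum_{i<j}\|F_{ij}\|^2$. Thus, for anti-Hermitian $F$,
\begin{equation}\label{eq:bog}
|\tr(F\wedge F)|\le|F|^2\,dx .
\end{equation}
The letters $c,C$ denote positive constants that may change from line to line. They may depend on parameters that have been fixed, but never on $g$, $L$, the time $T$ or the field.

\section{Algorithms and Notation}\label{sec:alg}

\subsection{Lattice Gauge Fields}

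Let $L$ be even, and divide $\T=(\R/L\Z)^4$ into unit cubes, called \textit{cells}. Their edges are \textit{links} and their two-dimensional faces are \textit{plaquettes}. Every point of a cell is within distance $1$ of its center.

A \textit{field} $U$ assigns to each oriented link $(v,w)$ a matrix $U_{vw}\in\SU(N)$, with $U_{wv}=U_{vw}^{-1}$. We write $U_\ell$ for its value on a positively oriented link $\ell$, and $U_p$ for its product around a plaquette $p$. A gauge transformation replaces $U_{vw}$ by $\omega_vU_{vw}\omega_w^{-1}$, with $\omega_v\in\SU(N)$. The Wilson action and measure are
\[
S(U)=\sum_p\|1-U_p\|^2,\qquad \mu(dU)\propto e^{-S(U)/g^2}\,dU,
\]
where $dU$ is product Haar probability measure. This is the usual normalization, with $\beta=2N/g^2$.

Each plaquette lies in four cells. Hence $S=\sum_ce_c$, where $e_c=\frac14\sum_{p\subset c}\|1-U_p\|^2$. For a cell center $x$, let $E_R(x)$ be the sum of $e_c$ over the cells whose centers are within distance $R$ of $x$. Define
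\[
\G(s,R)=\{U:\ E_R(x)<s\text{ for every cell center }x\}.
\]

A smooth $\SU(N)$ connection on a bundle over $\T$ has the integer \textit{charge} $\frac1{8\pi^2}\int\tr(F\wedge F)$, where $F$ is its curvature. Its \textit{transcription} is the field of parallel transports along links, in any frames at the vertices. We call the connection \textit{$(b,n)$-smooth} if $|F|\le bn^{-2}$ and $|\nabla F|\le bn^{-3}$. A fixed connection on the unit torus, rescaled to $\T$, is $(b,L)$-smooth with $b$ independent of $L$.

\subsection{Hamiltonian Monte Carlo Algorithms}

All processes in this paper start from $\mu$. Let $\nabla_\ell$ be the gradient with respect to left multiplication of $U_\ell$, with values in $\mathfrak{su}(N)$. Hamilton's equations are
\begin{equation}\label{eq:ham}
\dot U_\ell=\Pi_\ell U_\ell,\qquad\dot\Pi_\ell=-g^{-2}\nabla_\ell S(U).
\end{equation}

\begin{alg}[Ideal HMC]\label{alg:ideal}
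Draw independent standard Gaussian momenta $\Pi_\ell\in\mathfrak{su}(N)$, solve \eqref{eq:ham} for a prescribed time, and repeat. The trajectory lengths are arbitrary, and $T$ is the total integration time.
\end{alg}

By Liouville's theorem and conservation of energy, at every time the field has law $\mu$ and the momenta are standard Gaussian. So ideal HMC satisfies the following definition, with $\nu$ depending only on $N$.

\begin{defn}\label{def:cont}
A \textit{continuous sampler of speed $\nu$} is a random absolutely continuous path $(U_t)$ such that $U_t\sim\mu$ for all $t$, and $\E\exp(\|\dot U_{t,\ell}\|^2/\nu^2)\le2$ for every link $\ell$ and almost every $t$.
\end{defn}

\begin{alg}[Leapfrog HMC]\label{alg:leap}
Draw Gaussian momenta and apply $\tau/h$ leapfrog steps. One step consists of the kick $\Pi_\ell\mapsto\Pi_\ell-\frac h2g^{-2}\nabla_\ell S$, the drift $U_\ell\mapsto e^{h\Pi_\ell}U_\ell$, and a second kick. Accept or reject the result by the Metropolis rule, and repeat. Here $T$ counts trajectories. We assume that $\tau\le\tau_0$ for a fixed $\tau_0$, and that $h\le\exp(-g^{-3/2})$.
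\end{alg}

In the continuum limit, the condition on $h$ holds whenever $h$ is a negative power of $L$. This includes the usual tuning $h\propto1/L$.

\subsection{Langevin Dynamics and Link Updates}

\begin{alg}[Langevin dynamics]\label{alg:lang}
Run the diffusion with generator $\mathcal L=\Delta-g^{-2}\nabla S\cdot\nabla$.
\end{alg}

\begin{alg}[Link updates]\label{alg:link}
Visit links one at a time, on a schedule that is independent of the field and visits each link at most $1+T$ times on average in $[0,T]$. At each visit, apply a $\mu$-preserving Markov kernel that changes only that link.
\end{alg}

Algorithm \ref{alg:link} includes sweeps of Metropolis, heat-bath and overrelaxation updates. By \textit{heat-bath dynamics} we mean the case in which each link is resampled from its conditional law at the times of a rate-one Poisson process.

\section{The Barrier Between Topological Sectors}\label{sec:barrier}

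The construction of the charge rests on two observations.
\begin{enumerate}
\item Where the plaquettes are small, the field can be interpolated by a smooth connection that obeys \eqref{eq:bog} with almost no loss, even if the field is rough.
\item A region of bounded action has boundedly many cells with large plaquettes. They can be enclosed in balls whose boundaries carry almost no curvature, and then cut out.
\end{enumerate}
Two ways of cutting give charges that differ locally by an integer. Below the instanton action, that integer must be zero.

\subsection{Notation Related to Bundles and Excisions}

We interpolate with a spectral projection, as in the theory of almost flat bundles \cite{CGM}. Fix a smooth even function $\psi\ge0$, supported in $(-1,1)$ and non-increasing on $[0,1]$, with $\psi(y)^2+\psi(1-y)^2=1$ on $[0,1]$. For a vertex $v$, put $\psi_v(x)=\prod_i\psi(x_i-v_i)$. For vertices $v,w$ of a common cell, let $W_{vw}$ be the average, over the shortest lattice paths from $v$ to $w$, of the ordered product of $U$ along the path. Thus $W_{vv}=1$ and $W_{wv}=W_{vw}^*$. The block matrix
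\[
M(x)=\big(\psi_v(x)\psi_w(x)W_{vw}\big)_{v,w}
\]
is Hermitian and smooth in $x\in\T$. On a cell it depends only on the links of that cell, and a gauge transformation conjugates it by a constant unitary matrix.

Let $P(x)$ be the spectral projection of $M(x)$ for $(1/2,\infty)$. Where $P$ is smooth, its range is a Hermitian bundle with connection $P\,d$. We write $F$ for the curvature of this connection and $q=\frac1{8\pi^2}\tr(F\wedge F)$.

\begin{lemma}[Interpolation]\label{lem:interp}
There are $\eta_0,C_0>0$, depending only on $N$, with the following property. If $e_c<\eta_0$, then near the closed cell $c$ the projection $P$ has rank $N$ and is smooth in $x$ and $U$. Moreover
\[
\sup_c|F|^2\le C_0e_c,\qquad\int_c|q|\le(1+C_0\sqrt{e_c})\,\frac{e_c}{8\pi^2}.
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:interp}.
\end{proof}

Suppose that a Hermitian bundle of rank $N$ with a connection is given near the boundary of a ball $B$. Complex bundles over $S^3$ are trivial, so the bundle and connection extend over $B$. Modulo $\Z$, the number $\int_Bq$ is independent of the extension: it is the Chern--Simons invariant of the restriction to $\partial B$. Let $\cs(B)$ be its representative in $[-1/2,1/2)$.

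\begin{lemma}\label{lem:cs}
For every $\kappa>0$ there is $\epsilon>0$ such that, if $B$ has radius $r$ and $r\int_{\partial B}|F|^2<\epsilon$, then $|\cs(B)|<\kappa$.
\end{lemma}

\begin{proof}
This follows from Uhlenbeck's compactness theorem; see Appendix \ref{app:cs}.
\end{proof}

Fix $0<s<8\pi^2$. We choose constants in the following order. Take $\eta\in(0,\eta_0)$ so small that
\[
\theta:=(1+C_0\sqrt\eta)\,s/8\pi^2<1 .
\]
Put $m=\lceil8\pi^2/\eta\rceil+1$ and $\kappa=(1-\theta)/4m$, and take $\epsilon$ from Lemma \ref{lem:cs}. Take $\Lambda\ge7$ with $\epsilon\log(\Lambda/6)>8\pi^2C_0$. Finally, put
\begin{equation}\label{eq:R}
r_*=\Lambda^{m^2+1},\qquad R=4mr_*+2,
\end{equation}
and assume that $L\ge10R$. Call a cell \textit{bad} if $e_c\ge\eta$.

\begin{defn}[Excision]
An \textit{excision} for $U$ is a finite, possibly empty, family $\B$ of disjoint closed balls of radius less than $r_*$ such that:
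\begin{enumerate}
\item[(E1)] every bad cell lies in the interior of one of the balls;
\item[(E2)] each ball $B\in\B$, of radius $r$, satisfies $r\int_{\partial B}|F|^2<\epsilon$;
\item[(E3)] every ball of radius $4mr_*$ contains at most $m$ of the centers.
\end{enumerate}
For a family of disjoint balls satisfying (E1), define
\begin{equation}\label{eq:Q}
Q(U,\B)=\int_{\T\setminus\bigcup\B}q+\sum_{B\in\B}\cs(B).
\end{equation}
\end{defn}

The number \eqref{eq:Q} is an integer. Indeed, after extending the bundle over the balls, it is congruent modulo $\Z$ to $\int_\T q=\int_\T(c_2-c_1^2/2)$, and the intersection form of the $4$-torus is even. If there are no bad cells and $\B$ is empty, it is simply the Chern number of the interpolated bundle. Cutting out points where curvature concentrates is familiar from continuum gauge theory; see \cite{Sed}.

\begin{lemma}[Existence]\label{lem:exist}
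Let $U\in\G(s,R)$. Let $D$ consist of the centers of the bad cells and at most one further cell center. Then $U$ has an excision whose balls are centered at points of $D$, and whose interiors contain every point within distance $3$ of $D$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:exist}.
\end{proof}

\begin{lemma}[Uniqueness]\label{lem:uniq}
If $\B$ and $\B'$ are excisions for $U\in\G(s,R)$, then $Q(U,\B)=Q(U,\B')$.
\end{lemma}

\begin{proof}
Let $K$ be a connected component of the union of all the balls of both families. Replace the balls of $\B$ that lie in $K$ by those of $\B'$ that lie in $K$. The new family is disjoint. It satisfies (E1), because the two balls covering a given bad cell intersect. So the replacement changes \eqref{eq:Q} by an integer $\Delta_K$. These integers sum to $Q(U,\B')-Q(U,\B)$.

The component $K$ contains at most $2m$ balls. Otherwise some $2m+1$ of them would have connected union. Their centers would be within $4mr_*$ of one of them, and $m+1$ of them would belong to the same family, contrary to (E3). It follows that the centers of all cells meeting $K$ are within $R$ of a single cell center. These cells therefore have total action less than $s$.

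Now $\Delta_K$ is a signed sum of at most $2m$ terms $\cs(B)$ and of integrals of $q$ over the parts of $K$ covered by exactly one family. Up to a null set, these parts meet no bad cell. Lemmas \ref{lem:interp} and \ref{lem:cs} give $|\Delta_K|\le\theta+2m\kappa<1$. Hence $\Delta_K=0$.
\end{proof}

We write $Q(U)$ for the common value. It is gauge invariant.

\subsection{Main Barrier Theorem}

\begin{thm}\label{thm:barrier}
Let $0<s<8\pi^2$, and let $R$ be given by \eqref{eq:R}. For $L\ge10R$, the function $Q:\G(s,R)\to\Z$ has the following properties.
\begin{enumerate}
\item[(a)] It is locally constant.
\item[(b)] If $U,U'\in\G(s,R)$ differ at only one link, then $Q(U)=Q(U')$.
\item[(c)] For every $b$ and all $L\ge L_0(b)$, the transcription of any $(b,L)$-smooth connection lies in $\G(s,R)$, and its value of $Q$ is the charge of the connection.
\end{enumerate}
If $s>8\pi^2$, then for no $R$ are there functions on $\G(s,R)$ satisfying {\rm(a)} and {\rm(c)} for all large $L$.
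\end{thm}

\begin{proof}
See Appendix \ref{app:barrier}.
\end{proof}

The last assertion comes from shrinking an instanton until it disappears inside a cell. That the Wilson action decreases as an instanton shrinks is known from an expansion at large sizes \cite{GGSB} and from numerical computation \cite{EHN}. We need a bound valid at all sizes.

\begin{lemma}[Instanton path]\label{lem:path}
For every $\delta>0$ there is $b$ with the following property. Let $x$ be a cell center and $8\le n\le L/4$. There is a smooth path of fields $(V^u)_{0\le u\le1}$, equal to $1$ on all links farther than $3n/4$ from $x$, such that $V^0\equiv1$ and $S(V^u)\le8\pi^2+\delta$ for all $u$. The field $V^1$ is the transcription of a $(b,n)$-smooth connection that has charge $\pm1$ and is flat farther than $3n/4$ from $x$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:path}.
\end{proof}

\section{Applications to Sampling}\label{sec:appl}

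In this section we fix $0<\delta<1$, put $s=8\pi^2-\delta/2$, and take $R$ and $Q$ from Theorem \ref{thm:barrier}. We say that a process is \textit{frozen on $[0,T]$} if it stays in $\G(s,R)$ and $Q$ is constant along it during that time.

\subsection{Application: An Upper Bound on the Rate}

We first need to know that local action $s$ costs a factor $e^{-s/g^2}$, with no loss in the exponent and uniformly in $L$. This is a chessboard estimate \cite{FILS}; see \cite{KT} for such estimates in gauge theory. Appendix \ref{app:chess} gives a short proof.

\begin{lemma}\label{lem:chess}
There is $C=C(N)$ such that, for $g\le1/2$, even $L\ge4$ and any set $A$ of cells,
\[
\int\exp\Big(g^{-2}\sum_{c\in A}e_c\Big)\,d\mu\le g^{-C|A|}.
\]
\end{lemma}

To pass from rare fields to slow dynamics we use a flux argument. By Liouville's theorem, a stationary Hamiltonian trajectory crosses a hypersurface at a constant mean rate, given by an integral over that surface. Mangoubi, Pillai and Smith \cite{MPS} used this to bound the conductance of HMC. We apply a smoothed form of their bound to the surfaces $\{E_R(x)=s\}$.

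\begin{thm}[Freezing]\label{thm:upper}
There is $g_0=g_0(N,\delta,\tau_0)>0$ such that, for $g\le g_0$, even $L\ge10R$ and $T\ge0$, each of Algorithms \ref{alg:ideal}--\ref{alg:link} satisfies
\begin{equation}\label{eq:upper}
\P[\text{not frozen on }[0,T]]\le(1+T)\,L^4e^{-(8\pi^2-\delta)/g^2}.
\end{equation}
The same holds for every continuous sampler of speed $\nu$, with $1+\nu T$ in place of $1+T$.
\end{thm}

The proof is in Appendix \ref{app:upper}.

\subsection{Application: A Matching Lower Bound}

Let $\widetilde Q$ be \textit{any} measurable integer-valued extension of $Q$ to all fields. Since the next bound holds for every extension, it cannot be an artifact of the values assigned outside $\G(s,R)$.

\begin{thm}[Sharpness]\label{thm:lower}
There are $g_0,L_0>0$, depending only on $N$ and $\delta$, with the following property. For $g\le g_0$ and even $L$ with $L_0\le L\le e^{(2\pi^2-\delta)/g^2}$, the Langevin and heat-bath dynamics satisfy
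\[
\P[\widetilde Q(U_0)\ne\widetilde Q(U_1)]\ge L^4e^{-(8\pi^2+\delta)/g^2}.
\]
\end{thm}

The proof is in Appendix \ref{app:lower}.

\subsection{The Continuum Limit}

The scaling relation of asymptotic freedom is $\log(1/a)\sim24\pi^2/(11Ng^2)$. We use it only to select a regime of the parameters $g$ and $L$.

\begin{cor}\label{cor:cont}
Let $g\to0$ with $L$ even and $g^2\log L\to24\pi^2/11N$. Put $z=11N/3-4$. For each $0<\gamma<1$, the following hold if $\delta$ is small enough.
\begin{enumerate}
\item Each of Algorithms \ref{alg:ideal}--\ref{alg:link} is frozen on $[0,L^{z-\gamma}]$ with probability tending to $1$.
\item For the Langevin and heat-bath dynamics and small $g$,
\[
L^{-z-\gamma}\le\P[\widetilde Q(U_0)\ne\widetilde Q(U_1)]\le L^{-z+\gamma}.
\]
\item If $\max_k\mu(\widetilde Q=k)$ stays bounded away from $1$, then the spectral gaps of Langevin dynamics, heat-bath dynamics and leapfrog HMC are $O(L^{-z+\gamma})$.
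\end{enumerate}
\end{cor}

\begin{proof}
We have $L^4e^{-8\pi^2/g^2}=L^{-z+o(1)}$ and $24\pi^2/11N<2\pi^2-1$. Choose $\delta$ so that eventually $e^{\delta/g^2}\le L^{\gamma/2}$. Then Theorems \ref{thm:upper} and \ref{thm:lower} give the first two claims.

For the third, choose $I\subset\Z$ so that $Y=\mathbf 1\{\widetilde Q\in I\}$ has variance bounded below. The time-one kernel $K_1$ is reversible, and $\langle Y,(1-K_1)Y\rangle\le L^{-z+\gamma}$ by Theorem \ref{thm:upper}. So its gap is $O(L^{-z+\gamma})$. A continuous-time dynamics with gap $\lambda$ has time-one gap $1-e^{-\lambda}$.
\end{proof}

Letting $\delta$ tend to zero slowly with $g$ gives the exponents $z+o(1)$ quoted in the introduction.

\subsection{Dynamical Quarks}

A pair of hyperplanes $x_i=k$ and $x_i=k+L/2$, with $k\in\Z$, cuts $\T$ into two closed halves. Write $\vartheta$ for the reflection that exchanges them.

\begin{prop}\label{prop:quarks}
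Let $w\ge0$ be a function of the field, not identically zero, that is a polynomial of degree at most $d$ in the real and imaginary parts of the entries of each single link. Suppose that for every such reflection $w\circ\vartheta=w$, and that $\int f\,(f\circ\vartheta)\,w\,dU\ge0$ for all bounded real gauge-invariant functions $f$ of the links in one half. Then Theorem \ref{thm:upper} holds, for continuous samplers and link updates, with $\mu$ replaced by the measure proportional to $we^{-S/g^2}dU$. The constant $g_0$ depends on $w$ only through $d$.
\end{prop}

The proof is in Appendix \ref{app:chess}. An example is the determinant of an even number $N_f$ of degenerate Wilson quarks, with hopping parameter in $[0,1/6)$ and antiperiodic boundary conditions in all directions. Its reflection positivity is due to \cite{Lu77,MP}. The scaling regime is now $g^2\log L\to24\pi^2/(11N-2N_f)$, and the exponent $z$ in the upper bound becomes $(11N-2N_f)/3-4$. For two-flavor QCD this is $17/3$. We do not claim that it is sharp.

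\section{Discussion and Open Problems}\label{sec:disc}

\subsection{Autocorrelation Times}

Theorem \ref{thm:lower} creates instantons whose size is a large but fixed number of lattice spacings. To decorrelate the charge, such an instanton must go on to grow to a physical size. Semiclassically it meets no further barrier, but proving this would require control of the theory on all scales.

\textbf{Open Problem 1:} In the regime of Corollary \ref{cor:cont}, show that the law of $Q$ is non-degenerate and that the heat-bath autocorrelation time of $Q$ is $L^{z+o(1)}$.

\subsection{Other Charges and Other Algorithms}

In practice the charge is measured after smoothing the field by the Wilson flow \cite{Lu10}. The flow decreases the total action but may concentrate it, so it need not preserve $\G(s,R)$.

\textbf{Open Problem 2:} Show that, in the continuum limit, the charge measured at a fixed physical flow time agrees with $Q$ with high probability.

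Our lower bound uses the Dirichlet forms of the Langevin and heat-bath dynamics. We expect the same exponent for HMC with trajectories of unit length, but for HMC we have proved only the upper bound.

\begin{thebibliography}{99}
\bibitem{AT} A. Athenodorou and M. Teper. The glueball spectrum of SU(3) gauge theory in 3+1 dimensions. arXiv:2007.06422.
\bibitem{BPST} A. Belavin, A. Polyakov, A. Schwartz and Yu. Tyupkin. Pseudoparticle solutions of the Yang--Mills equations. \textit{Phys. Lett. B} 59 (1975), 85.
\bibitem{Bon} C. Bonanno et al. Ergodic topology sampling toward the continuum with stochastic normalizing flows. arXiv:2610.20747.
\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici. Conjecture de Novikov et fibr\'es presque plats. \textit{C. R. Acad. Sci. Paris} 310 (1990), 273.
\bibitem{DHZ} T. DeGrand, A. Hasenfratz and D. Zhu. Instantons and fixed point actions in SU(2) gauge theory. arXiv:hep-lat/9603015.
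\bibitem{DMV} L. Del Debbio, G. M. Manca and E. Vicari. Critical slowing down of topological modes. arXiv:hep-lat/0403001.
\bibitem{DPV} L. Del Debbio, H. Panagopoulos and E. Vicari. $\theta$ dependence of SU($N$) gauge theories. \textit{JHEP} 08 (2002), 044.
\bibitem{DKPR} S. Duane, A. Kennedy, B. Pendleton and D. Roweth. Hybrid Monte Carlo. \textit{Phys. Lett. B} 195 (1987), 216.
\bibitem{EHN} R. Edwards, U. Heller and R. Narayanan. The hermitian Wilson--Dirac operator in smooth SU(2) instanton backgrounds. arXiv:hep-lat/9801015.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. Lieb and B. Simon. Phase transitions and reflection positivity I. \textit{Comm. Math. Phys.} 62 (1978), 1.
\bibitem{GGSB} M. Garc\'ia P\'erez, A. Gonz\'alez-Arroyo, J. Snippe and P. van Baal. Instantons from over-improved cooling. arXiv:hep-lat/9309009.
\bibitem{Goc} M. G\"ockeler, A. Kronfeld, M. Laursen, G. Schierholz and U.-J. Wiese. Can the topological susceptibility be calculated from SU($N$) lattice gauge theories? \textit{Phys. Lett. B} 233 (1989), 192.
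\bibitem{HS} P. Hern\'andez and R. Sundrum. A new lattice action for studying topological charge. arXiv:hep-lat/9604009.
\bibitem{KT} T. Kov\'acs and E. Tomboulis. Absence of confinement in the absence of vortices. arXiv:hep-lat/9806030.
\bibitem{LTW} B. Lucini, M. Teper and U. Wenger. Topology of SU($N$) gauge theories at $T\simeq0$ and $T\simeq T_c$. \textit{Nucl. Phys. B} 715 (2005), 461.
\bibitem{Lu77} M. L\"uscher. Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories. \textit{Comm. Math. Phys.} 54 (1977), 283.
\bibitem{Lu82} M. L\"uscher. Topology of lattice gauge fields. \textit{Comm. Math. Phys.} 85 (1982), 39.
\bibitem{Lu10} M. L\"uscher. Topology, the Wilson flow and the HMC algorithm. arXiv:1009.5877.
\bibitem{LS} M. L\"uscher and S. Schaefer. Lattice QCD without topology barriers. \textit{JHEP} 07 (2011), 036.
\bibitem{Mal} A. Malacan. Slow and rapid mixing in $\Z_2$ hyperlattice gauge theory. arXiv:2611.19051.
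\bibitem{MPS} O. Mangoubi, N. S. Pillai and A. Smith. Does Hamiltonian Monte Carlo mix faster than a random walk on multimodal densities? arXiv:1808.03230.
\bibitem{MP} P. Menotti and A. Pelissetto. General proof of Osterwalder--Schrader positivity for the Wilson action. \textit{Comm. Math. Phys.} 113 (1987), 369.
\bibitem{PS} A. Phillips and D. Stone. Lattice gauge fields, principal bundles and the calculation of topological charge. \textit{Comm. Math. Phys.} 103 (1986), 599.
\bibitem{PT} D. Pugh and M. Teper. Topological dislocations in the continuum limit of SU(2) lattice gauge theory. \textit{Phys. Lett. B} 224 (1989), 159.
\bibitem{SSV} S. Schaefer, R. Sommer and F. Virotta. Critical slowing down and error analysis in lattice QCD simulations. arXiv:1009.5228.
\bibitem{Sed} S. Sedlacek. A direct method for minimizing the Yang--Mills functional over 4-manifolds. \textit{Comm. Math. Phys.} 86 (1982), 515.
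\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \textit{Comm. Math. Phys.} 400 (2023), 805.
\bibitem{SPKL} C. Stahl, B. Placke, V. Khemani and Y. Li. Slow mixing and emergent one-form symmetries in three-dimensional $\Z_2$ gauge theory. arXiv:2601.06010.
\bibitem{Uhl} K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \textit{Comm. Math. Phys.} 83 (1982), 31.
\end{thebibliography}

\appendix

\section{Proofs for the Topological Charge}

\subsection{Proof of Lemma \ref{lem:interp}}\label{app:interp}

Take $c=[0,1]^4$. Suppose first that the links of $c$ are $U_{vw}=\exp a_{vw}$, with $a_{vw}$ anti-Hermitian and $\|a_{vw}\|\le\zeta$, where $\zeta$ is small. All error terms below hold together with two derivatives in $x$.

For non-adjacent vertices, let $a_{vw}$ be the average, over the shortest paths from $v$ to $w$, of the sum of $a$ along the path. Put $a_{vv}=0$. Then $W_{vw}=1+a_{vw}+O(\zeta^2)$ and $a_{wv}=-a_{vw}=a_{vw}^*$. Put $t_i=\psi(1-x_i)^2$, which increases from $0$ to $1$. Then
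\[
\psi_v(x)^2=\varphi_v(t):=\prod_it_i^{v_i}(1-t_i)^{1-v_i},\qquad\sum_v\varphi_v=1 .
\]

\textit{The connection.} The column $X_0=(\psi_v1)_v$ is an isometry from $\mathbb C^N$, and
\[
M=X_0X_0^*+M_1+O(\zeta^2),\qquad(M_1)_{vw}=\psi_v\psi_wa_{vw}.
\]
So $M$ has $N$ eigenvalues near $1$ and the others near $0$. Thus $P$ has rank $N$ and is smooth near $c$. By antisymmetry, $X_0^*M_1X_0=\sum\varphi_v\varphi_wa_{vw}=0$. First-order perturbation theory gives $PX_0=X_0+M_1X_0+O(\zeta^2)$, and this is an isometry up to $O(\zeta^2)$. Orthonormalizing it gives a frame $X$ of the range of $P$ with
\[
X_v=\psi_v(1+b_v)+O(\zeta^2),\qquad b_v=\sum_w\varphi_wa_{vw}=-b_v^*.
\]
Since $\sum_v\psi_v\,d\psi_v=0$, the connection form in this frame is
\begin{equation}\label{eq:A}
X^*dX=\sum_v\varphi_v\,db_v+O(\zeta^2)=\sum_{v,w}\varphi_v\,d\varphi_w\,a_{vw}+O(\zeta^2).
\end{equation}

Let $\alpha=\sum_i\alpha_i(t)\,dt_i$ be the cubical Whitney form of $a$. That is, $\alpha_i$ interpolates the values of $a$ on the eight links in direction $i$, multilinearly in the other three variables. We claim that
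\begin{equation}\label{eq:whit}
\sum_{v,w}\varphi_v(t')\varphi_w(t)\,a_{vw}=\int_{[t',t]}\alpha ,
\end{equation}
where the integral is along the straight segment.

To see this, let $v$ and $w$ have independent Bernoulli coordinates with means $t'$ and $t$. Switch coordinate $i$ from $v_i$ to $w_i$ at an independent uniform time $u_i\in[0,1]$. This produces a uniformly chosen shortest path from $v$ to $w$, and the left side of \eqref{eq:whit} is the expected sum of $a$ along it. Given $u_i=u$, the other coordinates at time $u$ are independent Bernoulli variables, independent of $(v_i,w_i)$, with means given by $(1-u)t'+ut$. So direction $i$ contributes $(t_i-t_i')\,\alpha_i((1-u)t'+ut)$ on average. Integrating over $u$ proves \eqref{eq:whit}.

Differentiating \eqref{eq:whit} in $t$ at $t'=t$ shows that the sum in \eqref{eq:A} is the pullback $t^*\alpha$. Hence
\begin{equation}\label{eq:F}
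F=t^*d\alpha+O(\zeta^2).
\end{equation}

\textit{The estimates.} Let $f_p$ be the sum of $a$ around the plaquette $p$, so that $U_p=1+f_p+O(\zeta^2)$. The coefficient $(d\alpha)_{ij}$ is the bilinear interpolation of the values $f_p$ on the four plaquettes parallel to the $(i,j)$ plane. By convexity,
\[
\int_{[0,1]^4}|d\alpha|^2\,dt\le\frac14\sum_{p\subset c}\|f_p\|^2=e_c+O(\zeta^3).
\]
The map $x\mapsto t$ is monotone in each coordinate. So \eqref{eq:F}, a change of variables and \eqref{eq:bog} give $8\pi^2\int_c|q|\le e_c+O(\zeta^3)$. Also $|F|=O(\zeta)$.

Finally, choose a gauge in which the links of a spanning tree of $c$ equal $1$. Each remaining link is a product of boundedly many conjugates of plaquettes and their inverses. We may therefore take $\zeta=C\sqrt{e_c}$, which proves the lemma. \qed

\medskip
We also record the case of a smooth field.

\begin{lemma}\label{lem:smooth}
Fix $b$. For large $n$, the transcription of a $(b,n)$-smooth connection with curvature $\hat F$ satisfies, on every cell,
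\[
e_c=O(n^{-4}),\qquad\int_cq=\frac1{8\pi^2}\int_c\tr(\hat F\wedge\hat F)+O(n^{-5}).
\]
\end{lemma}

\begin{proof}
Use the radial gauge about the center $x_c$ of $c$. The connection form is $O(n^{-2})$ and $\hat F=\hat F(x_c)+O(n^{-3})$. Thus $\zeta=O(n^{-2})$. By Stokes' theorem, $f_p=\hat F_{ij}(x_c)+O(n^{-3})$ for $p$ parallel to the $(i,j)$ plane. So $d\alpha=\hat F(x_c)+O(n^{-3})$, and the claim follows from \eqref{eq:F}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cs}}\label{app:cs}

By scaling we may take $r=1$. If the lemma fails, there are smooth $\mathrm U(N)$ connections $A_k$ on the trivial bundle over $S^3$ with $\|F_{A_k}\|_{L^2}\to0$, for which
\[
\mathrm{CS}(A_k)=\frac1{8\pi^2}\int_{S^3}\tr\big(A_k\wedge F_{A_k}-\tfrac13A_k\wedge A_k\wedge A_k\big)
\]
stays at distance at least $\kappa$ from $\Z$.

Uhlenbeck's theorem \cite{Uhl} concerns a compact manifold and an exponent $p$ greater than half its dimension. It says that connections with curvature bounded in $L^p$ have a subsequence that converges weakly in $W^{1,p}$ after $W^{2,p}$ gauge transformations. We apply it with $p=2$. The limit is flat. By the local Coulomb gauge theorem of \cite{Uhl} it is locally gauge equivalent to zero, and hence globally so, since $S^3$ is simply connected.

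We may thus assume that $A_k\to0$ weakly in $W^{1,2}$, and so strongly in $L^4$. Then $\mathrm{CS}(A_k)\to0$. But $W^{2,2}$ gauge transformations on $S^3$ are continuous and can be approximated by smooth ones, so they change $\mathrm{CS}$ by integers. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:exist}}\label{app:exist}

Since $U\in\G(s,R)$, any ball of radius $R-1$ contains fewer than $8\pi^2/\eta$ centers of bad cells. It therefore contains at most $m$ points of $D$. In particular, (E3) holds for any balls centered at distinct points of $D$.

Join two points of $D$ if their distance is at most $r_*$, and let $\Gamma$ be a component of this graph. Then $|\Gamma|\le m$, since otherwise $m+1$ of its points would be within $mr_*$ of one of them. So fewer than $m^2$ distances occur between points of $\Gamma$. Choose $1\le k\le m^2$ such that none lies in $[\Lambda^k,\Lambda^{k+1})$. Being at distance less than $\Lambda^k$ is then an equivalence relation on $\Gamma$.

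Choose one point $x$ from each class. The points of its class are within $\Lambda^k$ of $x$, and all other points of $D$ are at distance at least $\Lambda^{k+1}$. Hence the shell
\[
2\Lambda^k\le|y-x|\le\Lambda^{k+1}/3
\]
is at distance more than $3$ from $D$. It meets no bad cell, so by Lemma \ref{lem:interp} the integral of $|F|^2$ over it is at most $C_0E_R(x)<8\pi^2C_0$. If (E2) failed for every sphere about $x$ in the shell, the integral would be at least $\epsilon\log(\Lambda/6)$, which is larger. So one of these spheres satisfies (E2), and we take the ball that it bounds.

The interior of this ball contains all points within distance $3$ of the class of $x$. This gives (E1). Balls from the same component have radii at most $\Lambda^{k+1}/3$ and centers at least $\Lambda^{k+1}$ apart. Balls from different components have radii at most $r_*/3$ and centers more than $r_*$ apart. So the balls are disjoint. \qed

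\subsection{Proof of Lemma \ref{lem:path}}\label{app:path}

Use coordinates $y$ centered at $x$, and put $r=|y|$. Regard $\hat y=y/r$ as a unit quaternion in $\SU(2)\subset\SU(N)$. Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For a small constant $\sigma>0$, put
\[
A^u=\chi(r/n)\,\frac{\rho^2}{\rho^2+r^2}\,\hat y^{-1}d\hat y,\qquad\rho=u\sigma n .
\]
For $r\le n/2$ this is the instanton of \cite{BPST} in singular gauge. Each of the six components of its curvature has squared norm $8\rho^4/(\rho^2+r^2)^4$. For $r\ge n/2$ the curvature is $O(\sigma^2n^{-2})$. So everywhere
\begin{equation}\label{eq:inst}
\|F_{ij}\|^2\le\frac{8\rho^4}{(\rho^2+r^2)^4}+C\sigma^4n^{-4}\,\mathbf 1\{r\le n\},
\end{equation}
with $C$ absolute.

No plaquette passes through $x$. Let $V^u$ be the field of parallel transports of $A^u$. It is smooth in $u$, and $V^0\equiv1$. For $u=1$, the gauge transformation $\hat y$ removes the singularity at $x$. We obtain a smooth connection on a bundle of charge $\pm1$, and by scaling it is $(b,n)$-smooth with $b=b(\sigma)$.

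It remains to bound the action. On a plaquette $p$ parallel to the $(i,j)$ plane, choose a gauge with $A_i=0$ on $p$ and $A_j=0$ on one side. Then $\partial_iA_j=F_{ij}$, and the plaquette variable is the transport along the opposite side. Therefore
\[
\|1-V^u_p\|^2\le\Big(\int_p\|F_{ij}\|\Big)^2\le\int_p\|F_{ij}\|^2 .
\]
The second term of \eqref{eq:inst} contributes at most $C\sigma^4$ to $S(V^u)$. For each of the six orientations, the first term contributes at most
\begin{equation}\label{eq:riem}
\sum_{y'\in(\Z+1/2)^2}\int_{\R^2}\frac{8\rho^4\,dy''}{(\rho^2+|y'|^2+|y''|^2)^4}.
\end{equation}
As a function of $y'$, the integrand is a positive mixture of the Gaussians $e^{-\lambda|y'|^2}$. By Poisson summation,
\[
\sum_{k\in\Z+1/2}e^{-\lambda k^2}=\sqrt{\pi/\lambda}\,\sum_{j\in\Z}(-1)^je^{-\pi^2j^2/\lambda}\le\sqrt{\pi/\lambda}=\int_\R e^{-\lambda k^2}dk .
\]
So \eqref{eq:riem} is at most the integral over $\R^4$, which is $4\pi^2/3$. Hence $S(V^u)\le8\pi^2+C\sigma^4$, and we choose $\sigma$ with $C\sigma^4\le\delta$. \qed

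\subsection{Proof of Theorem \ref{thm:barrier}}\label{app:barrier}

(a) An excision $\B$ for $U$ remains one for all nearby fields, since the conditions $e_c<\eta$ and (E2) are open. The Chern--Simons invariant is continuous modulo $\Z$, and $|\cs(B)|<\kappa<1/2$. So \eqref{eq:Q} is continuous in the field. Being an integer, it is locally constant.

(b) Apply Lemma \ref{lem:exist} to $U$, adding to $D$ the center of a cell that contains the link. All cells containing the link then lie in the interior of one ball. On the other cells, $e_c$ and $M$ are the same for $U$ and $U'$. So the same family is an excision for $U'$, and it gives the same value of \eqref{eq:Q}.

(c) By Lemma \ref{lem:smooth}, for large $L$ the transcription lies in $\G(s,R)$ and has no bad cells. Using the empty excision, $Q$ differs from the charge of the connection by $O(L^4\cdot L^{-5})$. Both are integers, so they are equal.

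Now let $s>8\pi^2$. Apply Lemma \ref{lem:path} with $\delta<s-8\pi^2$ and $n=L/4$. The path lies in $\G(s,R)$ for every $R$. Property (c) would give its endpoints the charges $0$ and $\pm1$ for large $L$, contrary to (a). \qed

\section{Proofs for the Algorithms}

\subsection{Proofs of Lemma \ref{lem:chess} and Proposition \ref{prop:quarks}}\label{app:chess}

Put
\[
Z(A)=\int\exp\Big(-g^{-2}\sum_{c\notin A}e_c\Big)dU,\qquad\Psi(A)=\log Z(A)-\Big(1-\frac{|A|}{L^4}\Big)\log Z(\emptyset).
\]
Then $\Psi$ vanishes on the empty set and on the set of all cells. We show that $\Psi\le0$.

Given a reflection $\vartheta$, let $A^+$ and $A^-$ be the two $\vartheta$-symmetric sets that agree with $A$ on one of the halves. The halves share only the links in the reflecting hyperplanes, which $\vartheta$ fixes. Conditioning on these links and using Cauchy--Schwarz gives $Z(A)^2\le Z(A^+)Z(A^-)$. Since $|A^+|+|A^-|=2|A|$, we get $2\Psi(A)\le\Psi(A^+)+\Psi(A^-)$. So if $A$ maximizes $\Psi$, then so do $A^+$ and $A^-$.

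Suppose that a maximizer contains a box of cells with a side of length $j<L$. Reflect in a face normal to that side, keeping the half in which the box adjoins the face. The result is a maximizer containing a box in which that side has length $\min(2j,L)$ and the other sides are unchanged. Starting from one cell and repeating, we reach the set of all cells. So the maximum of $\Psi$ is $0$.

The integral in the lemma is therefore $Z(A)/Z(\emptyset)\le Z(\emptyset)^{-|A|/L^4}$. If every link is within $g$ of the identity, then $S\le Cg^2L^4$. Hence $Z(\emptyset)\ge e^{-CL^4}(cg^{N^2-1})^{4L^4}\ge g^{CL^4}$. This proves Lemma \ref{lem:chess}.

For Proposition \ref{prop:quarks}, normalize $\int w\,dU=1$ and replace $dU$ by $w\,dU$ above. The hypothesis of reflection positivity gives the same Cauchy--Schwarz inequality. It remains to bound $Z(\emptyset)$.

The polynomials of degree at most $d$ form a finite-dimensional space of analytic functions on the connected group $\SU(N)$. So for some $k$, the Taylor polynomial of order $k$ at the identity determines such a function. By Taylor's theorem, any non-negative $f$ in this space satisfies, for small $g$,
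\[
\int_{\|V-1\|\le g}f(V)\,dV\ge cg^{k+N^2-1}\int f(V)\,dV .
\]
Apply this to $w$ one link at a time. Integrating out other links preserves both non-negativity and the degree bound, so again $Z(\emptyset)\ge g^{CL^4}$. Thus Lemma \ref{lem:chess} holds for the weighted measure, for small $g$. For continuous samplers and link updates, the proof of Theorem \ref{thm:upper} below uses no other property of $\mu$. \qed

\subsection{Proof of Theorem \ref{thm:upper}}\label{app:upper}

Let $s_1=s-\delta/8$. Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ below $s_1-\delta/8$ and $1$ above $s_1$. For a cell center $x$, put
\[
\Phi_x=\chi(E_R(x)),\qquad\mathcal A_x=\{E_R(x)\ge s_1-\delta/8\}.
\]
The function $\Phi_x$ depends on boundedly many links. It and its first two derivatives are bounded, and they vanish outside $\mathcal A_x$. By Lemma \ref{lem:chess} and Markov's inequality,
\[
\mu(\mathcal A_x)\le g^{-C}\varpi,\qquad\text{where }\varpi=e^{-(8\pi^2-3\delta/4)/g^2}.
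\]
If a process leaves $\G(s_1,R)$, then $\Phi_x$ takes the value $1$ for one of the $L^4$ centers $x$. In each case below, the factor $g^{-C}$ is absorbed by $e^{\delta/4g^2}$ to give \eqref{eq:upper}.

\textit{Continuous samplers and ideal HMC.} We have
\[
\sup_{t\le T}\Phi_x(U_t)\le\Phi_x(U_0)+C\int_0^T\mathbf 1_{\mathcal A_x}(U_t)\sum_\ell\|\dot U_{t,\ell}\|\,dt,
\]
where the sum is over the links on which $\Phi_x$ depends. Splitting at speed $\nu g^{-2}$ and using Definition \ref{def:cont} gives
\[
\E\big[\mathbf 1_{\mathcal A_x}(U_t)\|\dot U_{t,\ell}\|\big]\le\nu g^{-2}\mu(\mathcal A_x)+2\nu e^{-g^{-4}/2}.
\]
Hence
\begin{equation}\label{eq:exit}
\P[U_t\notin\G(s_1,R)\text{ for some }t\le T]\le(1+\nu T)L^4g^{-C}\varpi .
\end{equation}
Outside this event $Q$ is constant, by Theorem \ref{thm:barrier}(a).

\textit{Langevin dynamics.} Apply Dynkin's formula, stopped at time $T$ or when $\Phi_x$ first equals $1$. By stationarity, the probability that $\Phi_x$ reaches $1$ by time $T$ is at most
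\[
\mu(\mathcal A_x)+T\int|\mathcal L\Phi_x|\,d\mu\le(1+CTg^{-2})\,\mu(\mathcal A_x).
\]
Sum over $x$ and use Theorem \ref{thm:barrier}(a) again.

\textit{Link updates.} Condition on the schedule, so that the field has law $\mu$ after every update. The value of $\Phi_x$ changes only at visits to boundedly many links. So it reaches $1$ with probability at most $C(1+T)\mu(\mathcal A_x)$. Sum over $x$ and use Theorem \ref{thm:barrier}(b).

\textit{Leapfrog HMC.} The chain preserves $\mu$, so by a union bound it is enough to treat one trajectory. Run the exact flow \eqref{eq:ham} from the same field and momenta. By \eqref{eq:exit} and a Gaussian tail bound, two things hold outside an event of probability $L^4g^{-C}\varpi$. The exact path stays in $\G(s_1,R)$ up to time $\tau$, and initially $\max_\ell\|\Pi_\ell\|\le g^{-2}$. Since $\nabla_\ell S$ is bounded, the exact momenta then stay below $Cg^{-2}$.

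Measure distances in phase space by
\[
\max_\ell\|U_\ell-U_\ell'\|+g\max_\ell\|\Pi_\ell-\Pi_\ell'\|.
\]
Each $\nabla_\ell S$ is a fixed smooth function of boundedly many links, and $\|e^X-e^{X'}\|\le\|X-X'\|$ for anti-Hermitian $X,X'$. So one leapfrog step is $(1+Ch/g)$-Lipschitz for this distance. Its error along the exact path is at most $Ch^2g^{-4}$. The total error is therefore at most $Chg^{-4}e^{C\tau_0/g}$, which tends to $0$ because $h\le\exp(-g^{-3/2})$.

Join the exact endpoint to the proposal by a shortest geodesic on each link. For small $g$, every $E_R(x)$ changes by less than $\delta/8$ along this path, so the path lies in $\G(s,R)$. By Theorem \ref{thm:barrier}(a), the proposal has the same charge as the initial field. So the charge is unchanged whether or not the proposal is accepted. \qed

\subsection{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Both dynamics are reversible. Their Dirichlet forms are $\mathcal E=\sum_\ell\mathcal E_\ell$, where
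\[
\mathcal E_\ell(f)=\int\|\nabla_\ell f\|^2d\mu\qquad\text{or}\qquad\mathcal E_\ell(f)=\int|f-\E_\ell f|^2d\mu ,
\]
and $\E_\ell$ is conditional expectation given the links other than $\ell$. Let $K_t$ be the semigroup, and put
\[
Y=\mathbf 1\{\widetilde Q\text{ is odd}\},\qquad f=K_1Y,\qquad\mathsf p=\P[Y(U_0)\ne Y(U_1)]=2\langle Y,(1-K_1)Y\rangle .
\]
It is enough to bound $\mathsf p$ from below. For $\lambda\ge0$ we have $(1-e^{-\lambda})^2+\lambda e^{-2\lambda}\le2(1-e^{-\lambda})$. So the spectral theorem gives
\begin{equation}\label{eq:spec}
\int|Y-f|^2d\mu+\mathcal E(f)\le\mathsf p .
\end{equation}

\textit{Step 1: a local path.} Take the path $V^u$ of Lemma \ref{lem:path}, centered at $x$, with $\delta/4$ in place of $\delta$. Fix $n\ge R$ so large that $V^1$ has no bad cells and satisfies
\begin{equation}\label{eq:V1}
V^1\in\G(s,R),\qquad\Big|\,\Big|\int q\Big|-1\Big|<\frac12,\qquad S(V^1)>s .
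\end{equation}
This is possible by Lemma \ref{lem:smooth}, which gives $\max e_c=O(n^{-4})$ and $\int q=\pm1+O(1/n)$. The last inequality then follows from Lemma \ref{lem:interp}. We take $L_0=100n$.

Replace the path by a fine staircase approximation with the same endpoints. We may thus assume that it consists of $J$ smooth pieces, on each of which only one link moves, and that $S(V^u)\le8\pi^2+\delta/3$. Call a cell \textit{active} if it contains a link that moves. Active cells have centers within $n$ of $x$.

\textit{Step 2: inserting the path in a typical field.} Let $\mathcal C_x$ be the cube formed by the cells whose centers differ from $x$ by at most $4n$ in each coordinate. For a small constant $\xi>0$, let
\[
\U_x=\{U\in\G(s,n):\ \|U_\ell-1\|<\xi\text{ for all links }\ell\subset\mathcal C_x\}.
\]
Write $V^uU$ for the field with links $V^u_\ell U_\ell$. On $\mathcal C_x$ it is within $\xi$ of $V^u$, and on inactive cells it equals $U$. If $\xi$ is small enough, every $U\in\U_x$ has the following properties.
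\begin{enumerate}
\item[(i)] $S(V^uU)\le S(U)+s^+$ for all $u$, where $s^+=8\pi^2+\delta/2$.
\item[(ii)] $V^1U\in\G(s,R)$ and $Q(V^1U)=Q(U)\pm1$.
\item[(iii)] The field $V^1U$ has $E_n(x)>s$, and $E_n(y)<s$ whenever $|y-x|>2n$.
\end{enumerate}
Properties (i) and (iii) follow by continuity from the bounds on $S(V^u)$. For (ii), any sum $E_R(y)$ that involves an active cell involves only cells of $\mathcal C_x$, so it is less than $s$ by \eqref{eq:V1}. The other sums are unchanged. Neither $U$ nor $V^1U$ has a bad cell in $\mathcal C_x$. Lemma \ref{lem:exist} gives an excision for $U$ with balls centered at bad cells. These balls miss the active cells, so they also form an excision for $V^1U$. Hence $Q(V^1U)-Q(U)$ is the change in the integral of $q$ over the active cells. By \eqref{eq:V1} and continuity, this integer is $\pm1$.

We claim that $\mu(\U_x)\ge c_1$ for small $g$, with $c_1>0$ independent of $g$ and $L$. By Lemma \ref{lem:chess},
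\[
\mu(\G(s,n)^c)\le L^4g^{-C}e^{-s/g^2},
\]
which tends to $0$ by the upper bound on $L$. By the same lemma, the plaquettes of $\mathcal C_x$ tend to the identity in probability, uniformly in $L$. So, with probability at least $1/2$, the field lies in $\G(s,n)$ and a spanning-tree gauge brings all links of $\mathcal C_x$ within $\xi/2$ of $1$. For such a field, the gauge transformations that carry it into $\U_x$ have Haar measure bounded below. The claim follows because $\mu$ is gauge invariant.

\textit{Step 3: the cost of the path.} The map $U\mapsto V^uU$ preserves Haar measure. By (i), for any function $H\ge0$,
\begin{equation}\label{eq:cov}
\int_{\U_x}H(V^uU)\,\mu(dU)\le e^{s^+/g^2}\int_{V^u\U_x}H\,d\mu .
\end{equation}
Consider a piece $[u',u'']$ of the path on which the link $\ell$ moves. Then
\begin{equation}\label{eq:piece}
\int_{\U_x}|f(V^{u''}U)-f(V^{u'}U)|^2\mu(dU)\le Ce^{s^+/g^2}\mathcal E_\ell(f).
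\end{equation}
For Langevin dynamics $f$ is smooth, and we bound the squared difference by $C\int_{u'}^{u''}\|\nabla_\ell f(V^uU)\|^2du$ and apply \eqref{eq:cov}. For heat-bath dynamics, $\E_\ell f$ has the same value at the two endpoints. We subtract it and apply \eqref{eq:cov} at each endpoint.

By (ii), $|Y(V^1U)-Y(U)|=1$ on $\U_x$. Write this difference as two values of $Y-f$ plus $J$ increments of $f$. Square, integrate over $\U_x$, and use \eqref{eq:spec}, \eqref{eq:cov} and \eqref{eq:piece}. We obtain
\begin{equation}\label{eq:onex}
c_1\le3\mathsf p+Ce^{s^+/g^2}\Big(\int_{V^1\U_x}|Y-f|^2d\mu+\sum_{\ell\text{ moving}}\mathcal E_\ell(f)\Big).
\end{equation}

\textit{Step 4: summing over positions.} Choose at least $cL^4$ cell centers at mutual distances greater than $2n$, and use the translates of one fixed path. Their sets of moving links are disjoint. By (iii), the corresponding sets $V^1\U_x$ are disjoint too. Averaging \eqref{eq:onex} over these centers and using \eqref{eq:spec} gives
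\[
c_1\le3\mathsf p+CL^{-4}e^{s^+/g^2}\mathsf p .
\]
Since $L^4\le e^{s^+/g^2}$, it follows that $\mathsf p\ge cL^4e^{-s^+/g^2}$. For small $g$ this is at least $L^4e^{-(8\pi^2+\delta)/g^2}$. \qed

\end{document}
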